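\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\B{\mathbb{B}}
\def\H{\mathrm{H}}
\def\II{\mathrm{II}}
\def\dv{\operatorname{div}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The first eigenvalue of convex hypersurfaces]{On the first eigenvalue of convex hypersurfaces of dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J50, 53A07, 52A40}
\keywords{Hersch inequality, Chavel inequality, convex hypersurface, stability}

\begin{abstract}
We prove that for $n\geqslant4$ the round sphere is the only maximizer of the first eigenvalue of the Laplacian among closed convex hypersurfaces of $\R^{n+1}$ of given area. This extends Hersch's theorem on convex surfaces and settles, except for $n=3$, a problem left open by Bucur, Ferone, Nitsch and Trombetti. The main case is $n=4$, where we use test functions that depend nonlocally on the hypersurface. We also bound the isoperimetric deficit and the Hausdorff distance to a sphere by the optimal powers of the spectral deficit.
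\end{abstract}

\maketitle

\section{Introduction}

We write $\S^n$ and $\B^{n+1}$ for the unit sphere and the unit ball of $\R^{n+1}$. If $\Omega\subset\R^{n+1}$ is a bounded Lipschitz domain with boundary $\Sigma$, then $|\Omega|$ is its volume, $|\Sigma|$ is its perimeter, and $\lambda_1^\Sigma$ is the first nontrivial eigenvalue of the Laplacian of $\Sigma$. The volume radius $R_\Omega$, the area radius $R_\Sigma$ and the isoperimetric deficit $\delta(\Omega)\geqslant0$ are defined by
$$|\Omega|=|\B^{n+1}|R_\Omega^{n+1},\qquad|\Sigma|=|\S^n|R_\Sigma^n,\qquad1+\delta(\Omega)=(R_\Sigma/R_\Omega)^n.$$

The inequality of Chavel \cite{Cha} (see also Reilly \cite{Rei}) reads
\begin{equation}\label{chavel}
\lambda_1^\Sigma\leqslant\frac{n}{(n+1)^2}\Bigl(\frac{|\Sigma|}{|\Omega|}\Bigr)^2=\frac{n}{R_\Sigma^2}\bigl(1+\delta(\Omega)\bigr)^{2+\frac2n}.
\end{equation}
Aubry and Grosjean \cite{AG} showed that a domain which is almost extremal in \eqref{chavel} is almost isoperimetric, and they described how close its boundary is to a sphere. When $\Sigma$ is a topological $2$-sphere, Hersch's theorem \cite{Her} gives much more than \eqref{chavel}: the factor containing $\delta(\Omega)$ can be removed. This leads to the question:

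\smallskip
\centerline{\it Does the sphere maximize $\lambda_1$ among convex hypersurfaces of given area?}
\smallskip

Some geometric assumption is needed. Colbois, Dryden and El Soufi \cite[Theorem 1.4]{CDE} proved that for $n\geqslant3$ the product $\lambda_1^\Sigma R_\Sigma^2$ is unbounded on hypersurfaces diffeomorphic to $\S^n$. For convex $\Sigma$ they obtained
\begin{equation}\label{cde}
\lambda_1^\Sigma\leqslant A(n)\frac{n}{R_\Sigma^2},\qquad A(n)=\frac{(n+2)|\S^n|}{2|\S^{n-1}|},
\end{equation}
where $A(3)=5\pi/4$, $A(4)=4$ and $A(n)\to\infty$. Hersch's proof relies on uniformization, and in higher dimension it gives the sharp constant for the conformal class of the round metric (El Soufi and Ilias \cite{EI}). Bucur, Ferone, Nitsch and Trombetti \cite{BFNT} proved a sharp lower bound on the moment of inertia of a convex hypersurface, which gives
\begin{equation}\label{bfnt}
\lambda_1^\Sigma\leqslant\frac{n}{R_\Omega^2}=\frac{n}{R_\Sigma^2}\bigl(1+\delta(\Omega)\bigr)^{\frac2n}.
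\end{equation}
They point out in \cite[Section 3]{BFNT} that the problem with prescribed area is open.

\subsection{The sharp inequality}
By a convex hypersurface we mean the boundary of a compact convex set $\Omega$ with nonempty interior. No smoothness is required.

\begin{theorem}\label{main}
Let $n\geqslant4$. Every convex hypersurface $\Sigma=\partial\Omega$ of $\R^{n+1}$ satisfies
$$\lambda_1^\Sigma\,|\Sigma|^{2/n}\leqslant n\,|\S^n|^{2/n},$$
with equality only for round spheres. More precisely,
\begin{equation}\label{quant}
\lambda_1^\Sigma R_\Sigma^2\leqslant n-\frac1{1200}\Bigl(\frac{\delta(\Omega)}{1+\delta(\Omega)}\Bigr)^2.
\end{equation}
\end{theorem}

For these hypersurfaces, Theorem \ref{main} implies \eqref{chavel}, \eqref{cde} and \eqref{bfnt}. It also implies Reilly's bound $n\lambda_1^\Sigma|\Sigma|\leqslant\int_\Sigma\H^2$, where $\H$ is the sum of the principal curvatures, since $\int_\Sigma\H\geqslant n|\Sigma|/R_\Sigma$ by Minkowski's inequality (see \cite{Sch}).

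\begin{remark}\label{three}
We do not obtain the sharp inequality for $n=3$. In that dimension we only prove $\lambda_1^\Sigma R_\Sigma^2\leqslant\frac65\cdot3$, which replaces the factor $5\pi/4$ of \eqref{cde} by $6/5$.
\end{remark}

\subsection{Almost extremal hypersurfaces}
Let $\eta(\Sigma)=1-\lambda_1^\Sigma R_\Sigma^2/n$ be the deficit in Theorem \ref{main}, and let $d_H$ be the Hausdorff distance.

\begin{theorem}\label{stab}
Let $n\geqslant4$ and let $\Sigma=\partial\Omega$ be a convex hypersurface with $\eta(\Sigma)\leqslant1/C(n)$. Then there is a sphere $S$ of radius $R_\Sigma$ such that
$$\delta(\Omega)\leqslant C(n)\,\eta(\Sigma)^{\frac12},\qquad d_H(\Sigma,S)\leqslant C(n)R_\Sigma\,\eta(\Sigma)^{\frac2{n+4}}.$$
Both exponents are optimal.
\end{theorem}

In \cite[Theorem 5]{AG}, the first estimate is proved for all embedded hypersurfaces with $\eta$ replaced by the deficit $\gamma$ of \eqref{chavel}. We have $1+\gamma=(1+\delta)^{2+2/n}/(1-\eta)$, so $\eta\leqslant\gamma$. In some of the examples of Section \ref{examples}, $\eta$ is of order $\gamma^2$.

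\begin{remark}\label{quermass}
The area cannot be replaced by the next quermassintegral. If $R_\H\geqslant R_\Sigma$ is the radius of the sphere with the same total mean curvature as $\Sigma$, there are convex hypersurfaces arbitrarily close to $\S^n$ with $\lambda_1^\Sigma R_\H^2>n$ (see Section \ref{examples}).
\end{remark}

\subsection{About the proof}
Inequalities \eqref{chavel}, \eqref{cde} and \eqref{bfnt} use the coordinates as test functions. These cannot give Theorem \ref{main}, because the sphere does not minimize the moment of inertia among convex hypersurfaces of given area (see \cite{FLL}). We start from the radial projection $x/|x|$, whose components were used as test functions on hypersurfaces by Santhanam \cite{San}. We bound its energy with a weighted Minkowski formula, the weight depending on $|x|$ and on the angle between $x$ and the normal. A suitable weight quickly settles the case $n\geqslant5$ (Section \ref{radial}).

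For $n=4$ no weight works, because the radial projection has too much energy on flat faces (Remark \ref{fails}). To lower the energy, one must move the image of each face towards its centre. This correction jumps across the edges, and it has to be smoothed at a scale which varies along $\Sigma$. In Section \ref{corr} we do so by dilating $\Sigma$ by a fixed factor and projecting back onto $\Omega$, in the spirit of Moreau's regularization \cite{Mor}. The cost of the smoothing is linear in the second fundamental form. In Section \ref{four} we show that the curvature terms of the Minkowski formula pay for it.

\section{Preliminaries}

\subsection{Definitions and normalization}
The symbol $C(n)$ stands for positive constants depending only on $n$, and $u_+=\max(u,0)$. Integrals without a domain are taken over $\Sigma$ with respect to the area. The operators $d$, $\nabla$ and $\dv$ are tangential, and $\Delta=\dv\nabla$.

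The eigenvalue $\lambda_1^\Sigma$ is defined by the Rayleigh quotient. It is continuous under Hausdorff convergence of convex bodies. Indeed, view the boundaries as radial graphs over $\S^n$ from an interior point of the limit. The induced metrics are uniformly equivalent to the round one, and they converge almost everywhere since the gradients of the convex gauge functions do. Rellich's theorem then gives the convergence of the eigenvalues. It is therefore enough to prove our inequalities for smooth $\Sigma$.

The function $z\mapsto\int|x-z|$ is $C^1$ and proper. At a minimum point we have $\int\frac{x-z}{|x-z|}=0$. This point is interior to $\Omega$, since otherwise $\Sigma$ would lie on one side of a hyperplane through $z$. We say that $\Sigma$ is \emph{normalized} if it is smooth and convex, $0$ is interior to $\Omega$, and
$$|\Sigma|=|\S^n|,\qquad\int\frac{x}{|x|}=0.$$
Every smooth convex hypersurface can be normalized by a translation and a dilation.

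From now on $\Sigma$ is normalized. Let $\nu$ be its outer unit normal, $\II\geqslant0$ its second fundamental form and $\H=\operatorname{tr}\II$. We set
$$r=|x|,\qquad p=\scal x\nu>0,\qquad x^T=x-p\nu,\qquad q=|x^T|,$$
$$c=\frac pr,\qquad s=1-c^2=\frac{q^2}{r^2},\qquad t=1-c,\qquad\tau=\frac{1-c}{1+c},\qquad f=\frac1{r^2}-1,\qquad h=(1-r^2)_+.$$
All the scalar quantities here are functions of $(r,c)\in(0,\infty)\times(0,1]$. Our theorems will follow from the next estimate.

\begin{proposition}\label{key}
If $n\geqslant4$ and $\Sigma$ is normalized, then $\displaystyle(n-\lambda_1^\Sigma)|\Sigma|\geqslant\frac1{1200}\int t^2$.
\end{proposition}

\subsection{The radial projection}
The map $\pi=x/r$ is a diffeomorphism from $\Sigma$ to $\S^n$. Its singular values are $c/r$ and, $n-1$ times, $1/r$. Hence $|d\pi|^2=(n-s)r^{-2}$ and $\int cr^{-n}=|\S^n|=|\Sigma|$. Put
$$G=n-2+\frac{2c}{r^n}-\frac{n-s}{r^2}.$$
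The components of $\pi$ have mean zero and $|\pi|=1$, so
\begin{equation}\label{G}
\int G=n|\Sigma|-\int|d\pi|^2\leqslant(n-\lambda_1^\Sigma)|\Sigma|.
\end{equation}

\subsection{A weighted Minkowski formula}
A \emph{weight} is a continuous function $a(r,c)$ which is $C^1$ on each of the sets $\{r\leqslant1\}$ and $\{r\geqslant1\}$. We define
$$D=s(r\partial_r-c\partial_c),\qquad La=na+Da,\qquad\mathcal S[a]=\int La.$$
There is no ambiguity on $\Sigma\cap\{r=1\}$, where $s=|\nabla r|^2$ vanishes almost everywhere. In the variables $(p,q)$ we have $D=q\partial_q$. We will use the rules
$$Df=-2s(1+f),\quad Dc=-sc,\quad Ds=2sc^2,\quad D\tau=2c\tau,\quad Dh=-2q^2\ \text{ on }\{r<1\}.$$
We write $a\preceq a'$ if $a'-a$ is nonnegative and nonincreasing in $c$. If $0\preceq a_1\preceq a_1'$ and $0\preceq a_2\preceq a_2'$, then $a_1a_2\preceq a_1'a_2'$.

\begin{lemma}\label{mink}
If the weight $a$ is nonincreasing in $c$, then $\mathcal S[a]\geqslant\int ap\H$. In particular $a\preceq a'$ implies $\mathcal S[a]\leqslant\mathcal S[a']$.
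\end{lemma}

\begin{proof}
We have $\dv x^T=n-p\H$, $\scal{\nabla r}{x^T}=sr$ and $\scal{\nabla c}{x^T}=\II(x^T,x^T)/r-sc$. Thus
$$\dv(ax^T)=La-ap\H+\frac{\partial_ca}{r}\,\II(x^T,x^T).$$
The last term is nonpositive, and we integrate over $\Sigma$.
\end{proof}

\section{What the radial projection gives}\label{radial}

In this section $n\geqslant3$. We set
$$y=1-\frac{2t}{n+2},\qquad w=r^2y,\qquad\alpha=cy^{n/2},\qquad g=n-2+2\alpha-(n-s)y,$$
so that
\begin{equation}\label{Gw}
G-\frac gw=(n-2)(1-w^{-1})+2\alpha\,(w^{-n/2}-w^{-1}).
\end{equation}
For $k\geqslant2$ and $z\in[0,1]$ we have $(1-z)^{k-2}\geqslant1-(k-1)z$. Integrating twice gives
\begin{equation}\label{taylor}
(1-z)^k\geqslant1-kz+\frac{k(k-1)}2z^2\Bigl(1-\frac{(k-1)z}3\Bigr).
\end{equation}

\begin{lemma}\label{radw}
There is a weight $a\succeq0$ which vanishes for $w\geqslant1$ and satisfies $La\leqslant G-g/w$.
\end{lemma}

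\begin{proof}
Let $na=n-2+2w^{-n/2}-nw^{-1}$ for $w\leqslant1$, and $a=0$ for $w\geqslant1$. This is a $C^1$ nonincreasing function of $w$, so $a\succeq0$. We have $Dw=2mw$ with
$$m=\frac{s(n+c)}{n+2c},\qquad1-m=\frac cy\Bigl(1-t+\frac{t^2}{n+2}\Bigr).$$
Hence, for $w\leqslant1$,
$$La=(n-2)(1-w^{-1})+2(1-m)(w^{-n/2}-w^{-1}).$$
By \eqref{taylor}, $y^{n/2+1}\geqslant1-t+\frac{nt^2}{3(n+2)}$. So $\alpha\geqslant1-m$, and \eqref{Gw} gives the claim for $w\leqslant1$. For $w\geqslant1$ we use $\alpha\leqslant1$: the right side of \eqref{Gw} is at least $n-2+2w^{-n/2}-nw^{-1}$, which is nonnegative by Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $n\geqslant5$]
Inequality \eqref{taylor} gives $y^{n/2}\geqslant1-\frac{nt}{n+2}+\frac{n(n-2)t^2}{3(n+2)^2}$. Since $s=2t-t^2$, it follows that
$$g\geqslant t^2\Bigl(\frac{n-6+2t}{n+2}+\frac{2n(n-2)}{3(n+2)^2}(1-t)\Bigr)\geqslant\frac3{49}t^2.$$
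The last step is checked at $t=0$ and $t=1$. Where $w\leqslant1$, Lemma \ref{radw} gives $G-La\geqslant g$. On $\{r\geqslant1\}$, $G$ is nondecreasing in $r$ because $n-s\geqslant nc$. As $G=g$ when $w=1$, we also have $G-La=G\geqslant g$ where $w\geqslant1$. We conclude by Lemma \ref{mink} and \eqref{G}.
\end{proof}

\begin{proof}[Proof of Remark \ref{three}]
For $n=3$ we have $y=(3+2c)/5$ and $y^{3/2}\geqslant(2+3c)/5$. Thus
$$5(3-s)y=6+4c+3c^2+2c^3\leqslant6+\tfrac{12}5c(2+3c)\leqslant6(1+2\alpha).$$
It follows that
$$\tfrac56|d\pi|^2\leqslant\frac{1+2\alpha}w=1+\frac{2c}{r^3}-\Bigl(G-\frac gw\Bigr).$$
By Lemmas \ref{radw} and \ref{mink}, the integral of the right side is at most $3|\Sigma|$.
\end{proof}

\begin{remark}\label{fails}
For $n=4$ no weight $a\geqslant0$ satisfies $La\leqslant G$. Indeed $q^3La=\partial_q(q^4a)$, so we would have $\int_0^{q_0}Gq^3\,dq\geqslant0$ for all fixed $p$ and all $q_0$. But for $p^2=1-\varepsilon$ and $q^2=\varepsilon z$ we find $G=\frac14\varepsilon^2(11z^2-20z+8)+O(\varepsilon^3)$, and $\int_0^{6/5}(11z^2-20z+8)z\,dz<0$.
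\end{remark}

\section{A nonlocal correction in dimension four}\label{corr}

In this section and the next one, $n=4$.

\subsection{A regularization of the field $x^T$}
Let $\Pi$ be the nearest point projection of $\R^5$ onto $\Omega$. For $x\in\Sigma$ we define
$$x'=\Pi\bigl(\tfrac{25}{24}x\bigr),\qquad V(x)=24(x'-x).$$
The point $\frac{25}{24}x$ lies outside $\Omega$. So $V$ is smooth, $x'\in\Sigma$, and $x-V=24(\frac{25}{24}x-x')$ is an outer normal vector at $x'$. If $x$ and $x'$ have the same tangent hyperplane, then $V=x^T$. We set
$$B=\scal xV,\qquad b=\scal{x^T}V,\qquad N=-\scal V\nu.$$

\begin{lemma}\label{V}
The field $V$ has the following properties:
\begin{enumerate}
\item $N\geqslant0$ and $|V|^2\leqslant B\leqslant b\leqslant q^2$,
\item $|dV|^2\leqslant96-23\dv V$,
\item $\scal V{dV(x^T)}=\scal{\nabla B}{x^T}+24q^2-25b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x'\in\Omega$, we have $N\geqslant0$, and so $B=b-pN\leqslant b\leqslant q|V|$. Since $x\in\Omega$, we have $\scal{x-V}{x-x'}\leqslant0$, that is $|V|^2\leqslant B$. Hence $|V|\leqslant q$, and (1) follows.

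The projection satisfies $|\Pi z_1-\Pi z_2|^2\leqslant\scal{\Pi z_1-\Pi z_2}{z_1-z_2}$ (see \cite{Mor}). For a unit tangent vector $e$ we therefore have $dV(e)=25v-24e$ with $|v|^2\leqslant\scal ve$. Then
$$|dV(e)|^2\leqslant576-575\scal ve=24-23\scal{dV(e)}e.$$
Summing over an orthonormal basis gives (2).

Finally, the vector $24\,dx'(x^T)=24x^T+dV(x^T)$ is tangent at $x'$, hence orthogonal to $x-V$. Together with $\scal x{dV(x^T)}=\scal{\nabla B}{x^T}-b$, this gives (3).
\end{proof}

There is no pointwise lower bound on $|V|$ in terms of $q$. The next lemma gives one in the mean. It involves the weight
$$a_*=\frac{(f+\frac38t)_+^2}{1+c}\succeq0,$$
which for $r\leqslant1$ expands as
\begin{equation}\label{astar}
a_*=\frac{1+\tau}2f^2+\frac34\tau f+\frac9{64}t\tau.
\end{equation}

\begin{lemma}\label{defect}
We have $\displaystyle\int_{\Sigma\cap\{r<1\}}\Bigl(\frac f{2r^2}+\frac{q^2}{36}\Bigr)\bigl(q^2-|V|^2\bigr)\leqslant\frac9{50}\,\mathcal S[a_*]$.
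\end{lemma}

\begin{proof}
Let $\sigma_0=24/25$. For $\sigma\in[\sigma_0,1]$ put
$$F(r,z)=\Bigl(\frac{1+z^2/9}{r^2}-1\Bigr)_+^2,\qquad F_\sigma=F\bigl(\sqrt{p^2+\sigma^2q^2},\,\sigma q\bigr).$$
The function $F$ is nonincreasing in $r$ and nondecreasing in $z\geqslant0$. So $F(r,q)-F(r,|V|)\geqslant0$ on $\Sigma$. Where $r<1$, this difference is at least $\bigl(\frac{2f}{9r^2}+\frac{q^2}{81}\bigr)(q^2-|V|^2)$. It is thus enough to prove
\begin{equation}\label{FF}
\int\bigl(F(r,q)-F(r,|V|)\bigr)\leqslant\frac2{25}\,\mathcal S[a_*].
\end{equation}

We mark with a prime the quantities evaluated at $x'$. The vectors $x$ and $V$ both have the projection $\sigma_0(x')^T$ on the tangent space at $x'$. Moreover $0<\scal x{\nu'}\leqslant p'$. Hence $r^2\leqslant p'^2+\sigma_0^2q'^2$ and $|V|\geqslant\sigma_0q'$, so that $F(r,|V|)\geqslant F_{\sigma_0}(x')$. The map $x\mapsto x'$ is $\sigma_0^{-1}$-Lipschitz. It is onto $\Sigma$, because every outer normal ray meets $\sigma_0^{-1}\Sigma$. The area formula gives $\int F(r,|V|)\geqslant\sigma_0^4\int F_{\sigma_0}$. Since $\sigma\partial_\sigma F_\sigma=DF_\sigma$, the left side of \eqref{FF} is at most
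$$\int\bigl(F_1-\sigma_0^4F_{\sigma_0}\bigr)=\int_{\sigma_0}^1\sigma^3\,\mathcal S[F_\sigma]\,d\sigma.$$

By Lemma \ref{mink}, it remains to check that $F_\sigma\preceq2a_*$. We have
$$F_\sigma=(f+\beta s)_+^2\,(1-\varepsilon s)^{-2},\qquad\beta=1-\tfrac89\sigma^2<\tfrac3{16},\qquad\varepsilon=1-\sigma^2<0.08.$$
Comparing values and derivatives in $c$, we see that $(f+\beta s)_+^2\preceq(f+\frac38t)_+^2$. Also $(1-\varepsilon s)^{-2}\preceq1+\tau$, because $2\varepsilon(1-\varepsilon)^{-3}\leqslant\frac14\leqslant d\tau/ds$. The product of these two relations is $F_\sigma\preceq2a_*$.
\end{proof}

\subsection{The energy of the corrected map}
Our test map is $\pi+\xi$, where
$$\xi=-\frac h{12}V.$$
It is Lipschitz. We set
$$Y=\scal V{c\pi-\nu}=N+\frac{cB}r,\qquad\Gamma=\frac{hs}{12}\bigl(4+6h-6s-r^2\bigr).$$

\begin{proposition}\label{energy}
The quantity $\mathcal E=\int\bigl(2\scal{d\pi}{d\xi}-8\scal\pi\xi+|d\xi|^2\bigr)$ satisfies
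$$\mathcal E\leqslant-\int\Gamma+\mathcal S\Bigl[\frac{h^2}6+\frac{hq^2}{72}+\frac9{50}a_*\Bigr]+\frac16\int\H\Bigl(\frac{hY}r+h^2N\Bigr).$$
\end{proposition}

\begin{proof}
All the integrals in this proof are over $\Sigma\cap\{r<1\}$. From $\Delta x=-\H\nu$ and $|\pi|=1$ we get
$$-\Delta\pi=|d\pi|^2\pi+\Bigl(\frac\H r-\frac{2c}{r^2}\Bigr)(\nu-c\pi).$$
Since $|d\pi|^2=(3+c^2)/r^2$ and $3+3c^2-4r^2=2+4h-3s$, this gives
$$\int\bigl(2\scal{d\pi}{d\xi}-8\scal\pi\xi\bigr)=\int\frac h6\Bigl(\frac{\H Y}r-\frac{2cN}{r^2}-\frac{(2+4h-3s)B}{r^3}\Bigr).$$
We have $(2+4h-3s)/r\geqslant2+3h-3s$. This is clear if the numerator is nonnegative. Otherwise the numerator lies in $[-1,0)$ and $h<\frac14$, so that $1/r\leqslant1+h$ and the inequality again holds. We drop the term in $N$ and write $B=q^2-(q^2-B)$. Using $0\leqslant q^2-B\leqslant q^2-|V|^2$, $h/r^2=f$ and $2+3h\leqslant3/r^2$, we obtain
\begin{equation}\label{lin}
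\int\bigl(2\scal{d\pi}{d\xi}-8\scal\pi\xi\bigr)\leqslant\int\Bigl(\frac{h\H Y}{6r}-\frac{hs}6(2+3h-3s)+\frac f{2r^2}\bigl(q^2-|V|^2\bigr)\Bigr).
\end{equation}

Next, since $\nabla h=-2x^T$,
$$144|d\xi|^2=h^2|dV|^2-4h\scal V{dV(x^T)}+4q^2|V|^2.$$
The divergence theorem gives
$$\int h^2\dv V=\int(4hb-h^2\H N),\qquad-\int h\scal{\nabla B}{x^T}=\int B(4h-hp\H-2q^2).$$
With parts (2) and (3) of Lemma \ref{V}, and $Bhp\H\geqslant0$, we deduce
\begin{align*}
\int h^2|dV|^2&\leqslant\int\bigl(96h^2-92hb+23h^2\H N\bigr),\\
-4\int h\scal V{dV(x^T)}&\leqslant\int\bigl(16hB-8q^2B-96hq^2+100hb\bigr).
\end{align*}
We add these inequalities and use part (1) of Lemma \ref{V}:
$$144\int|d\xi|^2\leqslant\int\Bigl(96(h^2-hq^2)+24hq^2-4q^4+4q^2\bigl(q^2-|V|^2\bigr)+24h^2\H N\Bigr).$$
As $L(h^2)=4(h^2-hq^2)$ and $L(hq^2)=6hq^2-2q^4$, this reads
$$\int|d\xi|^2\leqslant\mathcal S\Bigl[\frac{h^2}6+\frac{hq^2}{72}\Bigr]+\int\Bigl(\frac{hq^2}{12}+\frac{q^2}{36}\bigl(q^2-|V|^2\bigr)+\frac{h^2\H N}6\Bigr).$$
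Adding \eqref{lin} and applying Lemma \ref{defect} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{key} in dimension four}\label{four}

For $n=4$ we have
\begin{equation}\label{G4}
G=2cf^2-t(3-c)f-t^2.
\end{equation}

\subsection{Hypersurfaces passing close to the origin}
Lemma \ref{mink} controls $p\H$, whereas Proposition \ref{energy} involves $\H$. So we first treat the case where $p$ is small somewhere. No correction is needed there.

\begin{lemma}\label{close}
If $p\leqslant\frac18$ at some point of $\Sigma$, then $\int G\geqslant0.002\,|\Sigma|$.
\end{lemma}

\begin{proof}
Let $E=f+t/3$ and $a=\frac{5(2+c)}{8(1+c)^2}E_+^2\succeq0$. We claim that
\begin{equation}\label{waste}
G-La\geqslant\frac c{10}f_+^2-0.027.
\end{equation}
By \eqref{G4}, $G=2cE^2-\frac13t(9+c)E-\frac19ct^2$. Since $ct^2\leqslant\frac4{27}$, the claim holds where $E\leqslant0$. Where $E\geqslant0$, we have $DE=-2sE-\frac13s(4+c)$, and therefore
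$$La=\frac{15c}8E^2-\frac5{12}\tau(2+c)(4+c)E,$$
$$G-La-\frac c{10}f^2=\frac c{40}E^2+\frac\tau{60}(20-46c+9c^2)E-\frac{11}{90}ct^2.$$
The last term is at least $-0.0182$. Moreover $20-46c+9c^2\geqslant-2(17c-8)$. So the sum of the first two terms is nonnegative if $17c\leqslant8$. Otherwise, as $(1+c)^2\geqslant4c$, it is at least
$$-\frac{\tau^2(17c-8)^2}{90c}\geqslant-\frac{(25-17c-8/c)^2}{360}\geqslant-\frac{(25-2\sqrt{136})^2}{360}\geqslant-0.008.$$
This proves \eqref{waste}.

By assumption there is a unit vector $e$ with $\scal xe\leqslant\frac18$ on $\Sigma$. The function $z=\scal\cdot e$ has distribution $\frac34(1-z^2)\,dz$ on $\S^4$. Changing variables by $\pi$, we get
$$\frac1{|\Sigma|}\int cf_+^2=\frac1{|\S^4|}\int\frac c{r^4}h^2\geqslant\frac34\int_{1/8}^1(1-z^2)\Bigl(1-\frac1{64z^2}\Bigr)^2dz>0.29.$$
It remains to integrate \eqref{waste} and to use Lemma \ref{mink}.
\end{proof}

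\subsection{Two pointwise inequalities}
We define the weight
$$A=\begin{cases}\frac{16}{15}a_*&\text{if }r\geqslant1,\\[3pt]
\bigl(\frac12+\frac35\tau+\frac15\tau^2\bigr)f^2+\frac45\tau f+\frac3{20}t\tau+\frac1{12}h^2s&\text{if }r\leqslant1.\end{cases}$$
By \eqref{astar}, it is continuous and $A\succeq a_*+\frac1{20}\tau f_+$. We also have $hq^2\preceq4\tau f_+$ and $\tau f_+\preceq\frac43a_*$. Since $\frac4{72}-\frac1{20}=\frac1{180}$, it follows that
\begin{equation}\label{Adom}
A-\frac{hq^2}{72}\succeq\Bigl(1-\frac1{135}\Bigr)a_*\succeq\frac{49}{50}a_*.
\end{equation}

The first inequality says that the gain $\Gamma$ removes the obstruction of Remark \ref{fails}.

\begin{lemma}\label{flux}
We have $G+\Gamma-LA\geqslant\frac1{50}\tau|f|$.
\end{lemma}

\begin{proof}
If $K_0,K_1,K_2$ depend only on $c$, then
\begin{multline}\label{Lquad}
L(K_2f^2+K_1f+K_0)=(4c^2K_2+DK_2)f^2\\
+\bigl((4-2s)K_1+DK_1-4sK_2\bigr)f+4K_0+DK_0-2sK_1.
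\end{multline}
We consider three regions.

(1) Let $f\leqslant-\frac38t$. Then $\Gamma=LA=0$, and \eqref{G4} gives
$$G\geqslant t|f|\Bigl(\frac{3c}4+3-c-\frac83\Bigr)\geqslant\frac{t|f|}{12}.$$

(2) Let $-\frac38t\leqslant f\leqslant0$. Then $\Gamma=0$, and we apply \eqref{Lquad} with $K_2=\frac{16}{15(1+c)}$, $K_1=\frac45\tau$ and $K_0=\frac3{20}t\tau$. We find
\begin{align*}
15(1+c)(G-LA)&=(14ct-4c^2)f^2+t(5t^2+4c^2)|f|+\tfrac94ct^3\\
&\geqslant t|f|\bigl(5t^2+\tfrac52c^2\bigr)\geqslant\tfrac53t|f|.
\end{align*}

(3) Let $f>0$, and put $\rho=r^2=1-h$. Formula \eqref{Lquad} gives
$$G-L\Bigl(A-\frac{h^2s}{12}\Bigr)=\frac\tau5\Bigl(2c^2f^2+(3-6c-c^2)f+\frac34ct^2\Bigr).$$
Moreover $L(h^2s)=hs\bigl((6-2s)h-4\rho s\bigr)$, so that
$$\Gamma-\frac{L(h^2s)}{12}=\frac{hs}{12}\bigl(4c^2+\rho(1-2c^2)\bigr).$$
Since $hs=\tau f\rho(1+c)^2$, we obtain $G+\Gamma-LA\geqslant\tau f\,\Theta$ with
$$\Theta=\frac{3-6c-3c^2}5+\frac{2c^2}{5\rho}+\frac{(1+c)^2}{12}\Bigl((1+2c^2)\rho-(1-2c^2)\rho(1-\rho)\Bigr).$$
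We must show that $\Theta\geqslant0.02$. By the arithmetic-geometric mean inequality and the bound $3(1+2c^2)\geqslant(1+2c)^2$,
$$\frac{2c^2}{5\rho}+\frac{(1+c)^2(1+2c^2)\rho}{12}\geqslant\frac{2c(1+c)(1+2c)}{\sqrt{90}}\geqslant0.21\,c(1+c)(1+2c).$$
Therefore
$$\Theta\geqslant\varphi(c)-\frac{(1+c)^2(1-2c^2)_+}{48},\qquad\varphi(c)=0.42c^3+0.03c^2-0.99c+0.6.$$
If $c^2\geqslant\frac12$, then $\Theta\geqslant\varphi(c)\geqslant0.615-0.66\sqrt{11/14}>0.02$. If $c^2\leqslant\frac12$, then $\varphi(c)\geqslant\varphi(1/\sqrt2)>0.063$ and $(1+c)^2(1-2c^2)\leqslant2(1+c^2)(1-2c^2)\leqslant2$. So $\Theta\geqslant0.063-\frac1{24}>0.02$.
\end{proof}

The second inequality absorbs the mean curvature term of Proposition \ref{energy}.

\begin{lemma}\label{curv}
At every point of $\Sigma$ where $p\geqslant\frac18$, we have
$$\frac45a_*-\frac{h^2}6\geqslant\frac1{6p}\Bigl(\frac{hY}r+h^2N\Bigr).$$
\end{lemma}

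\begin{proof}
We may assume $r<1$. By Lemma \ref{V}(1), $V$ lies in the ball of centre $x/2$ and radius $r/2$. Hence $N\leqslant rt/2$. The vector $c\pi-\nu$ is orthogonal to $x$ and has norm at most $1$, so $Y\leqslant r/2$. Since $B\leqslant q^2$, we also have $Y\leqslant r(t/2+cs)$.

Suppose that $c\geqslant\frac14$. Then $N/p\leqslant\frac52\tau$ and
$$\frac Yp\leqslant\tau\Bigl(\frac1{2c}+\frac32+2c+c^2\Bigr)\leqslant5\tau,$$
by convexity of the bracket on $[\frac14,1]$. We use $h\leqslant h/r\leqslant f$, $t\geqslant\tau$ and \eqref{astar}. The difference between the two sides of the claimed inequality is then at least
$$\Bigl(\frac25(1+\tau)-\frac16-\frac5{12}\tau\Bigr)f^2-\frac7{30}\tau f+\frac9{80}\tau^2\geqslant\frac{13}{60}f^2-\frac7{30}\tau f+\frac9{80}\tau^2.$$

Suppose that $c\leqslant\frac14$. Then the right side of the claimed inequality is at most $\frac23(h+h^2)\leqslant\frac23f$. So the difference is at least
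$$\frac{16}{25}\Bigl(f+\frac9{32}\Bigr)^2-\frac{f^2}6-\frac23f=\frac{71}{150}f^2-\frac{23}{75}f+\frac{81}{1600}.$$
Both quadratics have negative discriminant, hence are nonnegative.
\end{proof}

\subsection{End of the proof}
By Lemma \ref{close} and \eqref{G}, we may assume that $p\geqslant\frac18$ on $\Sigma$. Proposition \ref{energy} and Lemma \ref{flux} give
$$\int G-\mathcal E\geqslant\frac1{50}\int\tau|f|+\mathcal S\Bigl[A-\frac{hq^2}{72}-\frac9{50}a_*-\frac{h^2}6\Bigr]-\frac16\int\H\Bigl(\frac{hY}r+h^2N\Bigr).$$
By \eqref{Adom} and Lemma \ref{mink}, the middle term is at least $\int p\H\,(\frac45a_*-\frac16h^2)$. By Lemma \ref{curv}, it dominates the last one. As $\tau\geqslant s/4$, we get
\begin{equation}\label{gain}
\int G-\mathcal E\geqslant\frac1{200}\int s|f|.
\end{equation}

Consider now the weight $a=(f+s/4)_+^2-f_+^2\succeq0$. For $f\geqslant0$ we have
$$La=\tfrac12L(sf)+\tfrac1{16}L(s^2)\leqslant\tfrac12(6sf-2s^2)+\tfrac12s^2.$$
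For $f\leqslant0$ we have
$$La=(f+s/4)_+\,(4c^2f-3s+sc^2)\leqslant-2s(f+s/4).$$
In both cases $La\leqslant3s|f|-s^2/2$. So Lemma \ref{mink} gives $\int t^2\leqslant\int s^2\leqslant6\int s|f|$, and \eqref{gain} yields $\int G-\mathcal E\geqslant\frac1{1200}\int t^2$.

Finally let $M=\int(1+2\scal\pi\xi)$. Since $-\frac1{12}\leqslant\scal\pi\xi\leqslant0$, we have $0<M\leqslant|\Sigma|$. Let $\bar\xi$ be the mean value of $\xi$. The map $\pi+\xi-\bar\xi$ has mean zero, and $\int|\pi+\xi-\bar\xi|^2=M+\int|\xi-\bar\xi|^2$. Therefore
$$\lambda_1^\Sigma M\leqslant\int|d\pi+d\xi|^2=4M-\int G+\mathcal E\leqslant4M-\frac1{1200}\int t^2.$$
This proves Proposition \ref{key}.\hfill$\square$

\section{Extremal and almost extremal hypersurfaces}

\subsection{Proof of Theorem \ref{main}}
Let $\Sigma$ be normalized. As in Fusco and Julin \cite{FJ}, we apply the divergence theorem to $x/|x|$ in $\Omega$:
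\begin{equation}\label{fj}
\int c=\int_\Omega\frac n{|x|}\,dx\leqslant|\S^n|R_\Omega^n=\frac{|\Sigma|}{1+\delta(\Omega)}.
\end{equation}
The inequality holds because, among sets of given volume, the middle integral is largest exactly for the ball centred at $0$. So the mean value of $t$ is at least $\delta(\Omega)/(1+\delta(\Omega))$. Proposition \ref{key} and the Cauchy--Schwarz inequality give \eqref{quant}. By scaling and approximation, \eqref{quant} holds for every convex hypersurface. If $\lambda_1^\Sigma R_\Sigma^2=n$, then $\delta(\Omega)=0$ and $\Omega$ is a ball.\hfill$\square$

\subsection{Proof of the estimates of Theorem \ref{stab}}
The first estimate follows from \eqref{quant}. For the second we may assume that $\Sigma$ is normalized, and we put $\ell=\max_\Sigma|r-1|\geqslant d_H(\Sigma,\S^n)$.

We first check that $\ell\leqslant\frac12$ when $\eta(\Sigma)$ is small. Along a sequence with $\eta\to0$ we have $\delta\to0$. By Fuglede's stability theorem for convex bodies \cite{Fug}, a subsequence of the domains converges in the Hausdorff sense to a unit ball containing $0$. By Proposition \ref{key}, $\int c\to|\S^n|$. So the limit ball gives equality in \eqref{fj} and is centred at $0$. Thus $\ell\to0$.

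For $|r-1|\leqslant\frac12$ we have
$$G=\bigl(n-2+2r^{-n}-nr^{-2}\bigr)+2t(r^{-2}-r^{-n})-t^2r^{-2}\geqslant\frac{(r-1)^2}{C(n)}-C(n)t^2.$$
Then \eqref{G} and Proposition \ref{key} give $\int(r-1)^2\leqslant C(n)\eta(\Sigma)$. On the other hand $\Omega$ contains the ball of radius $1-\ell$ centred at $0$, so $c\geqslant\frac{1-\ell}{1+\ell}$. As a function on $\S^n$, $r$ therefore has a gradient of norm $r\sqrt s/c\leqslant C(n)\sqrt\ell$. It follows that $|r-1|\geqslant\ell/2$ on a ball of $\S^n$ of radius $\sqrt\ell/C(n)$. Hence $\ell^{2+n/2}\leqslant C(n)\eta(\Sigma)$.\hfill$\square$

\subsection{Sharpness of the exponents}\label{examples}
We need a lower bound on $\lambda_1$. Let $W$ be the group of signed permutations of the coordinates of $\R^{n+1}$, and let $g_0$ be the round metric.

\begin{lemma}\label{lower}
Let $g_1$ be a measurable $W$-invariant metric on $\S^n$ with $\|g_1-g_0\|_\infty\leqslant1/C(n)$, and let $\kappa=\|g_1-g_0\|_{L^2}$. Then $\lambda_1(g_1)\operatorname{Vol}(g_1)^{2/n}\geqslant n|\S^n|^{2/n}-C(n)\kappa^2$.
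\end{lemma}

\begin{proof}
Every $W$-invariant quadratic form on $\R^{n+1}$ is a multiple of the Euclidean one. So all the nonzero linear functions have the same Rayleigh quotient $\mu$ for $g_1$, equal to the $g_1$-mean of $\operatorname{tr}_{g_1}g_0$. Thus $\mu=n+O(\kappa)$. The first order terms cancel in $\mu\operatorname{Vol}(g_1)^{2/n}$, which equals $n|\S^n|^{2/n}+O(\kappa^2)$.

Let $T(u,v)=\int_{\S^n}(\scal{du}{dv}_{g_1}-\mu uv)\,dv_{g_1}$. A function with zero $g_0$-mean splits as $u+v$, where $u$ is linear and $v$ contains only spherical harmonics of degree at least $2$. We have $T(u,u)=0$. Comparison with the round metric gives
$$T(v,v)\geqslant\|v\|_{H^1}^2/C(n),\qquad|T(u,v)|\leqslant C(n)\kappa\|u\|_{L^2}\|v\|_{H^1}.$$
Hence $T(u+v,u+v)\geqslant-C(n)\kappa^2\|u+v\|_{L^2}^2$ on a subspace of codimension one. By the max-min principle, $\lambda_1(g_1)\geqslant\mu-C(n)\kappa^2$.
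\end{proof}

Let $\varepsilon$ be small, and let $Z\subset\S^n$ be a $W$-invariant set of $k$ points at mutual distances larger than $2\varepsilon$. We consider the truncated ball
$$\Omega=\bigl\{x\in\B^{n+1}\ :\ \scal xe\leqslant\cos\varepsilon\ \text{ for all }e\in Z\bigr\}.$$
Through the radial projection, the metric of $\Sigma=\partial\Omega$ is $g_0+O(\varepsilon^2)$ on $k$ caps of radius $\varepsilon$, and $g_0$ elsewhere. By Lemma \ref{lower},
\begin{equation}\label{etaex}
\eta(\Sigma)\leqslant C(n)k\varepsilon^{n+4}.
\end{equation}
For each cap, the derivatives in $\varepsilon$ of the volume, the area and the total mean curvature are respectively
$$-|\B^n|\sin^{n+1}\varepsilon,\qquad-n|\B^n|(1-\cos\varepsilon)\sin^{n-1}\varepsilon,\qquad-n(n-1)|\B^n|(\sin\varepsilon-\varepsilon\cos\varepsilon)\sin^{n-2}\varepsilon.$$
Here each edge contributes its measure times the angle $\varepsilon$ to the total mean curvature. With $\omega=\frac{k|\B^n|\varepsilon^{n+2}}{(n+2)|\S^n|}$, we get as $\varepsilon\to0$
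$$R_\Omega=1-\omega+o(\omega),\qquad R_\Sigma=1-\frac\omega2+o(\omega),\qquad R_\H=1-\frac\omega3+o(\omega).$$

We can take $k\geqslant\varepsilon^{-n}/C(n)$, by choosing a separated set in a fixed ball inside a fundamental domain of $W$ and taking its orbit. Then $\delta(\Omega)\sim n\omega/2$ is of order $\varepsilon^2$, while $\eta(\Sigma)\leqslant C(n)\varepsilon^4$. So the exponent $\frac12$ is optimal.

We can also take for $Z$ the $2n+2$ unit vectors of the axes. Then $\Sigma$ contains most of $\S^n$ and some points of norm $\cos\varepsilon$. Its distance to any sphere is thus at least $\varepsilon^2/C(n)$, while $\eta(\Sigma)\leqslant C(n)\varepsilon^{n+4}$. So the exponent $\frac2{n+4}$ is optimal, and the proof of Theorem \ref{stab} is complete.

In both cases \eqref{etaex} gives $\eta(\Sigma)=o(\omega)$. Hence $\lambda_1^\Sigma R_\H^2=n\bigl(1+\omega/3+o(\omega)\bigr)>n$ for small $\varepsilon$, which proves Remark \ref{quermass}.

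\end{document}
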